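\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=3cm, a4paper]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\def\norm#1{\|#1\|}
\def\jb#1{\langle#1\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Power loss in the Mizohata--Takeuchi conjecture]{On the power loss in the Mizohata--Takeuchi conjecture for spheres and paraboloids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
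We disprove the local Mizohata--Takeuchi conjecture for the sphere and the paraboloid in all dimensions. In fact, the conjectured weighted extension estimate fails by a fixed power of the radius on every non-flat $C^3$ submanifold of $\R^d$. We first obtain a logarithmic loss by testing Schr\"odinger waves on a staircase modelled on a stable L\'evy process, and then raise this loss to a power by means of number fields of high degree. As a consequence, Stein's weighted inequality fails for Bochner--Riesz means of small positive order. We also show that Mizohata's condition does not imply $L^2$ well-posedness for Schr\"odinger equations with first order terms in dimensions $d\geq2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about weighted $L^2$ estimates for the Fourier extension operator
\begin{align*}
\cE_Sg(x)=\int_S e^{2\pi i x\cdot\xi}g(\xi)\,d\sigma(\xi),\quad x\in\R^d,
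\end{align*}
where $d\geq 2$, $S\subset\R^d$ is a compact submanifold of dimension $1\leq k\leq d-1$, possibly with boundary, and $\sigma$ is its surface measure. The main examples are the sphere and the truncated paraboloid, for which $\cE_Sg$ solves the Helmholtz and the Schr\"odinger equation respectively. For a function $w$ on $\R^d$ put
\begin{align*}
X_m(w)=\sup\Big\{\int_\Pi |w|:\ \Pi\subset\R^d \text{ is an affine $m$-plane}\Big\}.
\end{align*}

The Mizohata--Takeuchi conjecture asserts that for hypersurfaces $S$ and weights $w\geq0$
\begin{align}\label{eq:MT}
\int_{\R^d}|\cE_Sg|^2w\,dx\les X_{d-k}(w)\norm{g}_{L^2(S)}^2.
\end{align}
It grew out of the work of Takeuchi \cite{Tak} and Mizohata \cite{Miz} on the Cauchy problem; for higher codimension see \cite{BNS}. For the sphere and radial weights it was proved in \cite{BRV,CS}. Cairo \cite{Cairo} showed that \eqref{eq:MT} fails by a factor $\log R$ on the ball $B_R$, for every $C^2$ hypersurface not lying in a hyperplane. This left open the {\it local} conjecture: for every $\epsilon>0$,
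\begin{align}\label{eq:MTloc}
\int_{B_R}|\cE_Sg|^2w\,dx\leq C_\epsilon R^\epsilon X_{d-k}(w)\norm{g}_{L^2(S)}^2,\quad R\geq1.
\end{align}
For convex hypersurfaces with non-vanishing curvature, Carbery, Iliopoulou and Wang \cite{CIW} proved \eqref{eq:MTloc} when $\epsilon>\frac{d-1}{d+1}$. Cairo and Zhang \cite{CZ} constructed, for each $l\geq 2$, convex $C^l$ hypersurfaces on which it fails when $\epsilon<\frac{d-1}{d-1+l}$. Those hypersurfaces are built together with the counterexample, and the exponent tends to zero as $l\to\infty$. To our knowledge, \eqref{eq:MTloc} has remained open for the sphere and the paraboloid, even in the plane.

Our aim is to decide \eqref{eq:MTloc} for a prescribed $S$. If $S$ lies in a $k$-plane, then \eqref{eq:MT} follows from Plancherel's theorem. The first theorem says that any curvature forces a power loss.

\begin{thm}\label{thm1}
There is an absolute constant $\delta>0$ with the following property. Let $S\subset\R^d$ be a $C^3$ submanifold of dimension $k$ whose second fundamental form does not vanish identically. Then for arbitrarily large $R$ there exist a compact set $V\subset B_R$ containing a unit ball, and $0\neq g\in L^2(S)$, such that
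\begin{align*}
\int_V|\cE_Sg|^2dx\geq R^{\delta}X_{d-k}(1_V)\norm{g}_{L^2(S)}^2.
\end{align*}
In particular, \eqref{eq:MTloc} is false for the sphere and the paraboloid for all $d\geq2$.
\end{thm}

\begin{rem}
The value of $\delta$ given by the proof is very small. We do not determine the optimal exponent for the sphere or the paraboloid.
\end{rem}

The proof has two parts. The first uses the idea by which Guo, Li, Nakanishi and Yan \cite{GLNY}, following Montgomery-Smith \cite{MS}, disproved the critical $L_t^2L_x^\infty$ Strichartz estimate. They evaluate the $TT^*$ kernel along a stable L\'evy path having the scaling of the equation. The kernel then loses its cancellation, and every dyadic scale contributes the same amount. We exchange the roles of time and space, and use a deterministic path which no straight line can follow for long. This gives a logarithmic loss, smaller than Cairo's, for the parabola.

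In the second part we place $N$ copies of this example at $N$ real embeddings of a number field, and read off their product at one further embedding. Each copy costs a constant depending on the root discriminant. In a class field tower this constant is bounded, so the logarithmic divergence beats it. The use of such towers to obtain power gains is borrowed from OpenAI's disproof of the unit distance conjecture (see \cite{Unit}) and from \cite{BSSZ}. Our exponential sums are number field versions of the lattice solutions in \cite{BBCRV}, and projections of high rank lattices also appear in \cite{CZ}.

A closely related problem, going back to Stein \cite{Stein}, is whether the Bochner--Riesz operators $T^\lambda$, with multipliers $(1-|\xi|^2)_+^\lambda$, are controlled by Kakeya type maximal functions. Let $\cM w(x)$ be the supremum of the averages of $w$ over all rectangular boxes containing $x$, of any shape and orientation. The inequality in question is
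\begin{align}\label{eq:Stein}
\int_{\R^d}|T^\lambda F|^2w\,dx\les\int_{\R^d}|F|^2(\cM w^s)^{1/s}dx,
\end{align}
with $s=1$, or in weaker form with any $s>1$. See \cite{CRS} for radial weights. A logarithmic loss in \eqref{eq:MT} is too small to contradict \eqref{eq:Stein} when $\lambda>0$ or $s>1$, but a power loss is enough.

\begin{thm}\label{thm2}
Let $d\geq2$, $\lambda\geq0$, $s\geq1$ and $2\lambda+1-\frac1s<\frac{2\delta}{d+3}$. Then \eqref{eq:Stein} fails.
\end{thm}

Finally we return to the question from which the conjecture arose. Let
\begin{align*}
P_b=i\partial_t+\Delta+b(x)\partial_{x_d},
\end{align*}
where $b$ is complex valued and bounded with all its derivatives. Well-posedness of the Cauchy problem in $L^2$ requires that for some $C,T>0$
\begin{align}\label{eq:energy}
\norm{u(t)}_{L^2}\leq C\Big(\norm{u(0)}_{L^2}+\int_0^t\norm{P_bu(s)}_{L^2}ds\Big),\quad 0\leq t\leq T,
\end{align}
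for all $u\in C_c^\infty(\R^{1+d})$. Mizohata \cite{Miz} proved that the condition
\begin{align}\label{eq:Miz}
\sup_{x\in\R^d,\,|\omega|=1,\,r>0}\Big|\Re\int_0^r b(x+s\omega)\,\omega_d\,ds\Big|<\infty
\end{align}
is necessary for well-posedness. It is sufficient for $d=1$, and the problem of Takeuchi and Mizohata is whether it is sufficient for $d\geq2$. Let $\cB$ be the completion of $C_c^\infty(\R^d)$ with respect to the seminorms $X_1(b)$ and $\norm{\partial^\alpha b}_{L^\infty}$, $|\alpha|\geq0$. This is a Fr\'echet space of smooth functions, all of which satisfy \eqref{eq:Miz}.

\begin{thm}\label{thm3}
Let $d\geq2$. For all $b$ in a dense $G_\delta$ subset of $\cB$, the estimate \eqref{eq:energy} fails for every $C,T>0$. In particular \eqref{eq:Miz} is not sufficient for $L^2$ well-posedness, even if $X_1(b)$ is arbitrarily small.
\end{thm}

Theorem \ref{thm3} needs only the logarithmic example, and we prove it in the appendix.

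\medskip

\noindent{\bf Notations.}
We write $e(s)=e^{2\pi is}$, $\hat\phi(y)=\int e(-y\cdot\xi)\phi(\xi)d\xi$ and $\jb{y}=(1+|y|^2)^{1/2}$. Points of the plane are written $p=(t,x)$, and
\begin{align*}
\gamma(\xi)=(\xi^2,\xi),\qquad Ef(p)=\int_\R e(p\cdot\gamma(\xi))f(\xi)\,d\xi.
\end{align*}
For a function $w$ on $\R\times\R^m$ let
\begin{align*}
\cT(w)=\sup_{x,v\in\R^m}\int_\R|w(t,x+tv)|\,dt.
\end{align*}
Thus $\cT(1_U)$ is the longest time that a free particle can spend in $U$. Squares are closed and have sides parallel to the axes. We write $|U|$ for Lebesgue measure and $\#Z$ for cardinality.

\section{A logarithmic loss along a stable staircase}

The goal of this section is the following example. All implicit constants in this section are absolute.

\begin{prop}\label{prop:seed}
For every integer $J\geq1$ there exist a union $\Omega\subset\R^2$ of $2^J$ disjoint squares of side $1/10$, and $f\in C_c^\infty(\R)$ with $\norm{f}_2=1$, such that
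\begin{itemize}
\item[(i)] $|Ef|^2\gtrsim J2^{-J}$ on $\Omega$;
\item[(ii)] every line meets at most $2^{10}\sqrt J$ of the squares.
\end{itemize}
In particular $\int_\Omega|Ef|^2\gtrsim\sqrt J\,\cT(1_\Omega)$.
\end{prop}

We work with the $TT^*$ kernel
\begin{align}\label{eq:K}
K(t,x)=\int_\R e(t\xi^2+x\xi)e^{-\pi\xi^2}d\xi=(1-2it)^{-1/2}\exp\Big(-\frac{\pi x^2}{1-2it}\Big).
\end{align}
To explain the choice of $\Omega$, we first carry out the computation of \cite{GLNY} in our setting. Let $\tau$ be the increasing $\frac12$-stable L\'evy process, so that $\E e^{-z(\tau(x+r)-\tau(x))}=e^{-r\sqrt z}$ for $r>0$ and $\Re z\geq0$. With $\omega=\sqrt\pi(1-i)$,
\begin{align*}
\E K(\tau(x+r)-\tau(x),r)&=\int_\R e(r\xi)e^{-r\omega|\xi|-\pi\xi^2}d\xi\\
&=\frac1r\Big(\frac1{\omega-2\pi i}+\frac1{\omega+2\pi i}\Big)+O(r^{-3}).
\end{align*}
The coefficient of $1/r$ has positive real part, so the kernel diverges logarithmically on the graph $t=\tau(x)$. Since (ii) has to hold for every line, we replace $\tau$ by a deterministic staircase with the same scaling: it has jumps of size about $4^j$ at spacing about $2^j$.

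\begin{proof}[Proof of Proposition \ref{prop:seed}]
Let $\rho=2+1/J$, so that $2^j\leq\rho^j\leq2^{j+1}$ for $0\leq j\leq J$. For a word $\e=(\e_0,\dots,\e_{J-1})\in\{0,1\}^J$ define
\begin{align*}
q_\e=\Big(128\sum_j\e_j4^j,\ \sum_j\e_j\rho^j\Big),\qquad Q_\e=q_\e+[0,\tfrac1{10}]^2,\qquad\Omega=\bigcup_\e Q_\e.
\end{align*}
We say that two distinct words {\it split at} $j$ if $j$ is the largest index at which they differ. Suppose that $\e,\e'$ split at $j$, with $\e_j=1$, and let $(t,x)\in Q_\e-Q_{\e'}$. Since
\begin{align*}
\rho^j-\sum_{i<j}\rho^i=\frac{(\rho-2)\rho^j+1}{\rho-1}\geq\frac{2^j}{2J}+\frac12,
\end{align*}
we have
\begin{align}\label{eq:incr}
64\cdot4^j\leq t\leq256\cdot4^j,\qquad \frac{2^{j-1}}{J}\leq x\leq2^{j+2}.
\end{align}
In particular the squares are disjoint. The same computation gives
\begin{align}\label{eq:incr2}
x\geq2^{j-1}\quad\text{if $j\geq1$ and }\e_{j-1}\geq\e'_{j-1}.
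\end{align}

{\bf Step 1:} proof of (i).

By \eqref{eq:incr}, the exponent in \eqref{eq:K} has modulus at most $\pi/8$ on $Q_\e-Q_{\e'}$. This is also true if $\e=\e'$. Hence $|\arg K|\leq3\pi/8$ on $\Omega-\Omega$. On $Q_\e-Q_{\e'}$ we therefore have $\Re K\sim|K|\sim2^{-j}$ if the words split at $j$, and $\Re K\sim|K|\sim1$ if they are equal. Exactly $2^j$ words split from a given one at $j$, so
\begin{align}\label{eq:log}
\sum_\e\Re K(p-q_\e)\sim\sum_\e|K(p-q_\e)|\sim J,\quad p\in\Omega.
\end{align}
Let $f_1(\xi)=e^{-\pi\xi^2}\sum_\e e(-q_\e\cdot\gamma(\xi))$. By \eqref{eq:log}, $|Ef_1|\gtrsim J$ on $\Omega$, and
\begin{align*}
\norm{f_1}_2^2\leq\int_\R e^{-\pi\xi^2}\Big|\sum_\e e(q_\e\cdot\gamma(\xi))\Big|^2d\xi=\sum_{\e,\e'}K(q_\e-q_{\e'})\les J2^J.
\end{align*}
Both bounds persist if $f_1$ is smoothly cut off to a sufficiently large interval. Normalizing in $L^2$ gives $f$.

{\bf Step 2:} proof of (ii).

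Fix a line and let $\Sigma$ be the set of words whose squares it meets. We may assume $\#\Sigma\geq2$. By \eqref{eq:incr} the line then has a slope $v=dx/dt\in(0,\infty)$, and if two words of $\Sigma$ split at $j$, then
\begin{align}\label{eq:slope}
2^{-9}J^{-1}\leq2^jv\leq2^{-4}.
\end{align}
This confines $j$ to at most $\log_2J+6$ consecutive integers. Call such a $j$ {\it exceptional} if $2^jv\geq2^{-9}$. There are at most six exceptional indices.

For $\e\in\Sigma$, let $I(\e)$ be the set of indices at which $\e$ splits from some other word of $\Sigma$. Suppose that $\e$ splits from $\e'\in\Sigma$ at $j$ and from $\e''\in\Sigma$ at $j-1$. Then both $\e$ and $\e''$ split from $\e'$ at $j$, and one of them agrees with $\e'$ at the index $j-1$. By \eqref{eq:incr} and \eqref{eq:incr2}, $j$ is exceptional. So no two non-exceptional elements of $I(\e)$ are consecutive, and \eqref{eq:slope} yields
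\begin{align*}
\#I(\e)\leq\tfrac12\log_2J+10.
\end{align*}
Now select a word of $\Sigma$ digit by digit from the top, tossing a fair coin whenever both digits can be completed to a word of $\Sigma$. The word $\e$ is selected with probability $2^{-\#I(\e)}\geq2^{-10}J^{-1/2}$. Hence $\#\Sigma\leq2^{10}\sqrt J$.
\end{proof}

\section{From a logarithmic loss to a power loss}

We now amplify Proposition \ref{prop:seed} to the following statement.

\begin{prop}\label{prop:power}
There is $\delta_0>0$ such that for arbitrarily large $R$ one can find a non-empty finite union $U\subset[0,2R]^2$ of unit squares, a function $f\in C_c^\infty(-1,1)$ with $\norm{f}_2=1$, and $\mu>0$, satisfying
\begin{align*}
|Ef|\geq\mu\ \text{ on }U,\qquad\mu^2|U|\geq R^{\delta_0}\cT(1_U).
\end{align*}
\end{prop}

We need one result from number theory, the existence of infinite class field towers of totally real fields (Golod--Shafarevich \cite{GS}; see also \cite{Mar}). We use it in the following form.

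\smallskip
{\it There are a constant $A\geq1$ and totally real number fields of arbitrarily large degree $N+1$ whose discriminants satisfy $D\leq A^N$.}
\smallskip

For such a field, let $\Lambda\subset\R^{N+1}$ be the image of its ring of integers under the $N+1$ real embeddings. We write $\alpha=(\alpha_0,\dots,\alpha_N)$. Then $\Lambda$ is a lattice of covolume $\sqrt D$, closed under coordinatewise multiplication. Traces and norms of algebraic integers are integers, so
\begin{align}\label{eq:norm}
\sum_{i=0}^N\alpha_i\in\Z\quad(\alpha\in\Lambda),\qquad\prod_{i=0}^N|\alpha_i|\geq1\quad(0\neq\alpha\in\Lambda).
\end{align}
The dual lattice $\Lambda^*$ is the image of the inverse different, a fractional ideal of norm $1/D$. Hence
\begin{align}\label{eq:dual}
\prod_{i=0}^N|\beta_i|\geq D^{-1}\quad(0\neq\beta\in\Lambda^*).
\end{align}

\begin{lem}\label{lem:sum}
Let $L,W\geq1$, and let $\phi_0,\dots,\phi_N\in C_c^\infty(\R)$ satisfy $|\hat\phi_i(y)|\leq L\jb{y}^{-4}$. Then, with an absolute constant $C\geq1$,
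\begin{align*}
\bigg|\frac{\sqrt D}{W}\sum_{\xi\in\Lambda}\phi_0\Big(\frac{\xi_0}W\Big)\prod_{i=1}^N\phi_i(\xi_i)-\prod_{i=0}^N\int_\R\phi_i\bigg|\leq(CL)^{N+1}D^3W^{-2}.
\end{align*}
\end{lem}

\begin{proof}
By Poisson summation, the difference equals
\[\sum_{0\neq\beta\in\Lambda^*}\hat\phi_0(W\beta_0)\prod_{i=1}^N\hat\phi_i(\beta_i).\]
By \eqref{eq:dual} we have $\jb{W\beta_0}\prod_{i\geq1}\jb{\beta_i}\geq W/D$ in each term. So the sum is bounded by
\[L^{N+1}D^2W^{-2}\sum_{\beta\in\Lambda^*}\prod_{i=0}^N\jb{\beta_i}^{-2}.\]
A half-open unit cube is a union of $D$ half-open boxes of volume $1/D$. By \eqref{eq:dual}, each of these contains at most one point of $\Lambda^*$. Summing over unit cubes, we see that the last sum is at most $C^{N+1}D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:power}]
Let $\Omega$ and $f_*$ be given by Proposition \ref{prop:seed}. Let $\mu_*=\min_\Omega|Ef_*|$, and let $n_*$ be the largest number of squares of $\Omega$ met by a line. Then $\mu_*^2|\Omega|\gtrsim\sqrt J\,n_*$, so we can fix $J$ such that
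\begin{align}\label{eq:gain}
\mu_*^2|\Omega|\geq4A^{3/2}n_*.
\end{align}
Fix $\chi\in C_c^\infty(-\frac1{100},\frac1{100})$ with $\chi\geq0$ and $\int\chi=1$. Let $L\geq1$ be a constant which exceeds the diameters of $\Omega$ and of the support of $f_*$. We will apply Lemma \ref{lem:sum} only to functions from a bounded subset of $C_c^\infty(\R)$ determined by $\Omega$, $f_*$ and $\chi$, and we take $L$ large enough for all of them. Put
\begin{align*}
W=M^N,\qquad R=W^2,
\end{align*}
where $M>8L^2$ is a constant so large that for all $N\geq1$
\begin{align}\label{eq:err}
(CL)^{N+1}A^{3N}W^{-2}\leq\min(1,\mu_*^N/4).
\end{align}
None of $J,L,M$ depends on $N$, which will tend to infinity.

{\bf Step 1:} the set $U$.

The points $((t_i,x_i))_{i=0}^N$ with $t,x\in\Lambda$ form a lattice $\Gamma\subset(\R^2)^{N+1}$ of covolume $D$. Averaging over translations, we find $a=(a_0,\dots,a_N)\in(\R^2)^{N+1}$ for which
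\begin{align*}
Z=(\Gamma+a)\cap\big(([0,1]\times[0,W])\times\Omega^N\big)
\end{align*}
has at least $W|\Omega|^N/D$ points. For $p=(p_0,\dots,p_N)\in Z$, with $p_i=(t_i,x_i)$, set
\begin{align*}
y(p)=(Rt_0,Wx_0)\in[0,R]^2,\qquad U=\bigcup_{p\in Z}\big(y(p)+[0,1]^2\big).
\end{align*}
If $p\neq p'$, then $t-t'$ or $x-x'$ is a non-zero element of $\Lambda$. Its coordinates with $i\geq1$ have modulus at most $L$, so by \eqref{eq:norm} its zeroth coordinate has modulus at least $L^{-N}$. As $WL^{-N}>1$, the squares forming $U$ are disjoint, and
\begin{align}\label{eq:U}
|U|\geq W|\Omega|^N/D.
\end{align}

{\bf Step 2:} intersections with lines.

Fix a line $\ell$ and let $Z_\ell$ be the set of $p\in Z$ for which $\ell$ meets $y(p)+[0,1]^2$. Given $p,p',p''\in Z_\ell$, put
\[\alpha_i=\det(p_i'-p_i,\,p_i''-p_i),\quad0\leq i\leq N.\]
Then $\alpha\in\Lambda$, since $\Lambda$ is a ring, and $|\alpha_i|\leq L^2$ for $i\geq1$. The points $y(p),y(p'),y(p'')$ lie in a rectangle with sides $\sqrt2R$ and $2\sqrt2$. Therefore
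\[RW|\alpha_0|=|\det(y(p')-y(p),\,y(p'')-y(p))|\leq8R.\]
It follows that $\prod_i|\alpha_i|\leq8L^{2N}/W<1$, and \eqref{eq:norm} forces $\alpha=0$. So for each $i\geq1$ the points $p_i$, $p\in Z_\ell$, lie on one line, and hence in at most $n_*$ squares of $\Omega$.

Divide $Z_\ell$ into at most $n_*^N$ classes according to the squares which contain $p_1,\dots,p_N$. If $p,p'$ are in the same class, then $\prod_{i=0}^N|t_i-t_i'|\leq10^{-N}$, so $t=t'$ by \eqref{eq:norm}. Thus all the unit squares from one class project to the same unit time interval. We conclude that
\begin{align}\label{eq:TU}
\cT(1_U)\leq n_*^N.
\end{align}

{\bf Step 3:} the wave.

For $\xi\in\Lambda$ let $\omega_\xi=e\big(-\sum_{i=0}^Na_i\cdot\gamma(\xi_i)\big)$. If $p\in Z$, then $\sum_i(p_i-a_i)\cdot\gamma(\xi_i)$ is an integer by \eqref{eq:norm}. Since $y(p)\cdot\gamma(\xi_0/W)=p_0\cdot\gamma(\xi_0)$, this gives the identity
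\begin{align}\label{eq:key}
\omega_\xi\,e\big(y(p)\cdot\gamma(\xi_0/W)\big)=\prod_{i=1}^Ne(-p_i\cdot\gamma(\xi_i)).
\end{align}
Define
\begin{align*}
c_\xi=\omega_\xi\,\chi\Big(\frac{\xi_0}W\Big)\prod_{i=1}^N\overline{f_*(\xi_i)},\qquad
h(\zeta)=\sum_{\xi\in\Lambda}c_\xi\,R\,\chi\Big(R\Big(\zeta-\frac{\xi_0}W\Big)\Big).
\end{align*}
The sum is finite and $h\in C_c^\infty(-1,1)$. By \eqref{eq:norm}, the numbers $\xi_0/W$ with $c_\xi\neq0$ are separated by at least $L^{-N}/W>1/R$, so the summands have disjoint supports. Apply Lemma \ref{lem:sum} with $\phi_0=\chi^2$ and $\phi_i=|f_*|^2$. By \eqref{eq:err} we get
\begin{align}\label{eq:h}
\norm{h}_2^2=R\norm{\chi}_2^2\sum_\xi|c_\xi|^2\les W^3/\sqrt D.
\end{align}

Now let $z=y(p)+z'$ with $p\in Z$ and $z'\in[0,1]^2$. By \eqref{eq:key},
\begin{align*}
Eh(z)=\sum_{\xi\in\Lambda}c_\xi\int\chi(\eta)\,e\Big(z\cdot\gamma\Big(\frac{\xi_0}W+\frac\eta R\Big)\Big)d\eta
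=\sum_{\xi\in\Lambda}\phi_0\Big(\frac{\xi_0}W\Big)\prod_{i=1}^N\phi_i(\xi_i),
\end{align*}
where $\phi_i(\zeta)=\overline{f_*(\zeta)}\,e(-p_i\cdot\gamma(\zeta))$ for $i\geq1$, and
\begin{align*}
\phi_0(\zeta)=\chi(\zeta)\int\chi(\eta)\,e\Big(z'\cdot\gamma(\zeta)+\frac zR\cdot\Big(2\zeta\eta+\frac{\eta^2}R,\ \eta\Big)\Big)d\eta.
\end{align*}
Since $p_i\in\Omega$ and $z/R\in[0,2]^2$, these functions stay in a bounded subset of $C_c^\infty(\R)$, as required. On the support of the last integrand, the argument of $e(\cdot)$ has modulus less than $1/6$. Hence $\Re\int\phi_0\geq1/2$. For $i\geq1$ we have $|\int\phi_i|=|Ef_*(p_i)|\geq\mu_*$. By Lemma \ref{lem:sum} and \eqref{eq:err},
\begin{align*}
|Eh(z)|\geq\frac{W\mu_*^N}{4\sqrt D},\quad z\in U.
\end{align*}

Let $f=h/\norm{h}_2$ and $\mu=\min_U|Ef|$. Then $\mu^2\gtrsim\mu_*^{2N}/(W\sqrt D)$ by \eqref{eq:h}. Combining this with \eqref{eq:U}, \eqref{eq:gain} and \eqref{eq:TU}, we obtain
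\begin{align*}
\mu^2|U|\gtrsim D^{-3/2}(\mu_*^2|\Omega|)^N\geq4^Nn_*^N\geq4^N\cT(1_U),
\end{align*}
with a constant independent of $N$. For large $N$ the left side is thus at least $2^N\cT(1_U)$. Since $R=M^{2N}$, the proposition holds with $\delta_0=\frac{\log2}{2\log M}$.
\end{proof}

\begin{rem}
The passage from one copy to $N$ copies loses the factor $D^{3/2}$, which does not depend on $J$. The logarithmic divergence is used only in \eqref{eq:gain}, to overcome this factor.
\end{rem}

\section{Curved submanifolds and Bochner--Riesz means}

At small scales every curved submanifold contains an approximate parabola. The scale we need is a fixed power of $1/R$, so the power loss survives.

\begin{proof}[Proof of Theorem \ref{thm1}]
A rigid motion and a dilation of $S$ change the quantities in the theorem only by constant factors. A non-zero symmetric bilinear map does not vanish on the diagonal. So we may assume that near the origin $S$ is the graph of a $C^3$ map $\Phi$ from $\R^k$ to $\R^{d-k}$ with
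\begin{align}\label{eq:Phi}
\Phi(\zeta)=(\zeta_1^2,0,\dots,0)+O(|\zeta||\zeta'|+|\zeta|^3),\quad\zeta=(\zeta_1,\zeta').
\end{align}
Write the points of $\R^d$ as $(x,z)$, with $x=(x_1,x')\in\R^k$ and $z=(z_1,z')\in\R^{d-k}$. The variables $\zeta',x'$ are absent if $k=1$, and $z'$ is absent if $k=d-1$.

Take $R,U,f,\mu$ from Proposition \ref{prop:power}. Since $\cT(1_U)\geq1$ and $|U|\leq4R^2$, we have $\mu\geq1/(2R)$. Put
\[\theta=R^{-3},\qquad\nu=\theta^{3k-1},\qquad H=(R\theta^{-4})^{d-k-1},\]
and define
\begin{align*}
V=\{(x,z):\ (\theta^4z_1,\theta^2x_1)\in U,\ |x'|\leq\theta^{-3},\ |z'|\leq R\theta^{-4}\}.
\end{align*}
On $V$ we have $|x|\les\theta^{-3}$ and $|z|\les R\theta^{-4}=R^{13}$. Moreover $|V|\sim\nu^{-1}\theta^{-4}H|U|$, and $V$ contains a ball of radius $\theta^{-2}/2$. Define $g$ in the graph coordinates by
\begin{align*}
g\,d\sigma=\nu^{-1}f(\zeta_1/\theta^2)\,1_{\{|\zeta'|\leq\theta^3/10\}}\,d\zeta,
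\end{align*}
so that $\norm{g}_{L^2(S)}^2\sim\nu^{-1}$. On the support of $g$ the error in \eqref{eq:Phi} is $O(\theta^5)$. As $\norm{f}_1\leq\sqrt2$, we get for $(x,z)\in V$
\begin{align*}
\cE_Sg(x,z)=Ef(\theta^4z_1,\theta^2x_1)\int_{|\eta|\leq1/10}e(\theta^3x'\cdot\eta)\,d\eta+O(R\theta).
\end{align*}
The integral has real part $\gtrsim1$, and $R\theta=R^{-2}\ll\mu$. Therefore
\begin{align}\label{eq:lower}
\int_V|\cE_Sg|^2\gtrsim\mu^2|V|\gtrsim R^{\delta_0}\,\theta^{-4}H\,\cT(1_U)\norm{g}_{L^2(S)}^2.
\end{align}
It remains to estimate the measure of $\Pi\cap V$ for an affine $(d-k)$-plane $\Pi$.

{\bf Case 1:} $\Pi$ is parallel to a unit vector whose $x$-component has length at least $1/2$.

Every line in this direction meets $V$ in length $O(\theta^{-3})$, and $V$ has diameter $O(R\theta^{-4})$. By Fubini's theorem, $\int_\Pi1_V\les\theta^{-3}H$.

{\bf Case 2:} there is no such vector.

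Then $\Pi$ is a graph $x=x^0+Gz$ with $\norm{G}\leq1$. For fixed $z'$, the point $(\theta^4z_1,\theta^2x_1)$ moves along a line in the plane as $z_1$ varies. It lies in $U$ for a set of $z_1$ of measure at most $\theta^{-4}\cT(1_U)$. Integrating in $z'$ gives $\int_\Pi1_V\les\theta^{-4}H\,\cT(1_U)$.

Hence $X_{d-k}(1_V)\les\theta^{-4}H\,\cT(1_U)$. Since $V\subset B_{R^{14}}$ for large $R$, the theorem follows from \eqref{eq:lower} with $\delta=\delta_0/15$.
\end{proof}

For the second theorem we use the familiar fact that, far from the support of $F$, the function $T^\lambda F$ looks like an extension from the sphere.

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that \eqref{eq:Stein} holds. Take $R,V,g$ from Theorem \ref{thm1} for the unit sphere $S$, and let $w=1_V$. Note that $X_1(w)\geq1$. The kernel of $T^\lambda$ is a multiple of $|x|^{-d/2-\lambda}J_{d/2+\lambda}(2\pi|x|)$, where $J_{d/2+\lambda}$ is the Bessel function. For $|x|\geq1$ it therefore equals
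\begin{align*}
|x|^{-\frac{d+1}2-\lambda}\big(c\,e(|x|)+\bar c\,e(-|x|)+O(|x|^{-1})\big),\quad c\neq0.
\end{align*}
Let $\rho=R^{(d+3)/2}$ and $F(y)=e(-|y|)\,g(-y/|y|)\,1_{\{\rho\leq|y|\leq2\rho\}}$. For $x\in B_R$ and $y=-r\omega$, with $\omega\in S$ and $\rho\leq r\leq2\rho$, we have $|x-y|=r+x\cdot\omega+O(R^2/\rho)$. Thus
\begin{align*}
T^\lambda F(x)=\int_\rho^{2\rho}\!\!\int_Sr^{\frac{d-3}2-\lambda}g(\omega)\big(c\,e(x\cdot\omega)+\bar c\,e(-2r-x\cdot\omega)+O(R^2/\rho)\big)d\sigma(\omega)\,dr.
\end{align*}
In the second term, an integration by parts in $r$ gains a factor $\rho^{-1}$. It follows that
\begin{align}\label{eq:far}
|\cE_Sg(x)|\les\rho^{\lambda-\frac{d-1}2}|T^\lambda F(x)|+R^2\rho^{-1}\norm{g}_{L^2(S)},\quad x\in B_R.
\end{align}

A box which meets both $B_R$ and the support of $F$ has a side of length $\gtrsim\rho$. Integrating first along that side, we find $\cM w\les X_1(w)/\rho$ on the support of $F$. Since $w^s=w$ and $X_1(w)\geq1$,
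\begin{align*}
\int|F|^2(\cM w^s)^{1/s}dx\les\rho^{d-1/s}X_1(w)\norm{g}_{L^2(S)}^2.
\end{align*}
We also have $|V|\les R^{d-1}X_1(w)$. So \eqref{eq:far} and \eqref{eq:Stein} give
\begin{align*}
\int_V|\cE_Sg|^2dx\les\big(\rho^{2\lambda+1-1/s}+R^{d+3}\rho^{-2}\big)X_1(w)\norm{g}_{L^2(S)}^2.
\end{align*}
By the assumption on $\lambda$ and $s$, the factor in parentheses is $o(R^\delta)$. This contradicts Theorem \ref{thm1}.
\end{proof}

\appendix

\section{Schr\"odinger equations with first order terms}

Here we prove Theorem \ref{thm3}. For an integer $m\geq1$, let $\cB_m$ be the set of $b\in\cB$ for which \eqref{eq:energy} holds with $C=m$ and $T=1/m$. These sets are closed, and any $b$ satisfying \eqref{eq:energy} for some $C,T$ lies in one of them. By Baire's theorem it suffices to show that each $\cB_m$ has empty interior.

Suppose instead that $\cB_m\supset b_0+\cU$, where $b_0\in C_c^\infty$ and
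\[\cU=\{b\in C_c^\infty(\R^d):\ X_1(b)<\epsilon,\ \norm{b}_{C^l}<\epsilon\}\]
for some $\epsilon>0$ and $l$. Given $b\in\cU$ and a test function $u$, we can translate both in space until $b_0$ vanishes on the support of $u$. Hence $\cU\subset\cB_m$. By density, for $b\in\cU$ the estimate \eqref{eq:energy} extends to $u\in C^1([0,T];L^2)\cap C([0,T];H^2)$.

Write $x=(y,z)\in\R^{d-1}\times\R$. Let $w(t,y)\in C_c^\infty$ be complex valued with $\cT(w)<\epsilon/4$, and put
\[b_\lambda(y,z)=\lambda^{-1}w\big(z/(2\lambda),y\big).\]
Consider a line with unit direction $\omega$. The integral of $|b_\lambda|$ over it is at most $4\cT(w)$ if $|\omega_d|\geq1/2$, and is $O(1/\lambda)$ otherwise. So $b_\lambda\in\cU$ for large $\lambda$. Given $v_0\in H^2(\R^d)$, let $v(t)=S_w(t)v_0$ solve
\begin{align*}
i\partial_tv+\Delta v+iw(t,y)v=0,\quad v(0)=v_0,
\end{align*}
and let $u_\lambda=e^{i(\lambda z-\lambda^2t)}v(t,y,z-2\lambda t)$. Then
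\begin{align*}
\norm{P_{b_\lambda}u_\lambda(t)}_{L^2}=\Big\|w\Big(t+\frac z{2\lambda},y\Big)(i+\lambda^{-1}\partial_z)v-iw(t,y)v\Big\|_{L^2},
\end{align*}
which tends to zero in $L^1(0,T)$ as $\lambda\to\infty$ by dominated convergence. So \eqref{eq:energy} shows that $\norm{S_w(T)}_{L^2\to L^2}\leq m$.

The same bound holds with $\kappa w$ in place of $w$, for complex $|\kappa|\leq1$. By the Duhamel series, the function $\kappa\mapsto\jb{S_{\kappa w}(T)v_0,e^{iT\Delta}v_0}_{L^2}$ is entire, and its derivative at zero is $-\int_0^T\!\int w|e^{it\Delta}v_0|^2dx\,dt$. Cauchy's estimate and homogeneity in $w$ now give
\begin{align}\label{eq:par}
\int_0^T\!\!\int_{\R^d}w\,|e^{it\Delta}v_0|^2dx\,dt\leq\frac{4m}\epsilon\,\cT(w)\norm{v_0}_{L^2}^2
\end{align}
for all non-negative $w(t,y)\in C_c^\infty$.

Take $v_0$ to be a tensor product and $w=w_1(t,y_1)\psi(y_2,\dots,y_{d-1})$ with $0\leq\psi\leq1$, where $\psi$ is absent if $d=2$. Then $\cT(w)\leq\cT(w_1)$. Letting $\psi$ increase to $1$, we obtain \eqref{eq:par} in one space dimension, for the weight $w_1$. Parabolic scaling and time translation remove the restriction to $[0,T]$. Since $Ef(t,\cdot)=e^{-it\partial_x^2/(2\pi)}Ef(0,\cdot)$, we arrive at
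\begin{align*}
\int_{\R^2}w_1|Ef|^2\,dt\,dx\les\cT(w_1)\norm{f}_2^2
\end{align*}
for all $0\leq w_1\in C_c^\infty(\R^2)$ and $f\in C_c^\infty(\R)$. Let $w_1$ increase to the characteristic function of the interior of $\Omega$. For large $J$ this contradicts Proposition \ref{prop:seed}, and Theorem \ref{thm3} follows. \qed

\end{document}
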